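# On Strong Solutions and Tamed Euler Approximations of SDEs with State-Dependent Delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study non-degenerate stochastic differential equations (SDEs) in which the length of the delay depends on the current state. They have a weak solution which is unique in law, and explicit tamed Euler schemes converge to it in law, also when the drift grows super-linearly. The solution is strong, and the schemes converge in $\mathcal L^q$, if the equation is scalar or if the delay enters only the drift. In general both conclusions fail, however smooth the coefficients are. We prove that the equation $dx_t=a(x_{t-\tau(x_t)})\,dw_t$ in $\mathbb R^d$, with a smooth non-constant scalar volatility $a$, has a strong solution beyond the maximal delay if and only if $\tau$ depends on a single linear coordinate. The same method gives uniformly elliptic Markov equations without strong solutions, up to the exact Watanabe–Yamada moduli of continuity.

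## 1 Introduction

Maturation times in population models, reaction times in markets and transmission times in control systems often depend on the state of the system. Deterministic equations with state-dependent delay have an extensive theory, surveyed in [11]. Their uniqueness theory rests on a simple fact: if the past trajectory $\varphi$ and the delay $\tau$ are Lipschitz continuous, then so is the map $x\mapsto\varphi(t-\tau(x))$.

This fact is of no use once the system is driven by a Wiener process, because the past trajectory is then only Hölder continuous of order less than $1/2$. The Lipschitz and monotonicity conditions in the theory of stochastic functional differential equations, see [13, 23], thus fail even for smooth coefficients. Stochastic equations with state-dependent delay and their discretisations were considered by Kazmerchuk and Wu [14], with financial applications in view, and by Akhtari [1]. For delays which depend on the current state, we know of neither a proof of pathwise uniqueness from smoothness and non-degeneracy of the coefficients nor a counterexample. This question also decides whether the solution can be approximated strongly at all.

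We answer it by building on the approach of Dareiotis, Kumar and Sabanis [6]. Following Gyöngy and Sabanis [9], they view a delay equation on each short interval as an SDE with random coefficients. They then carry out the taming of [12, 19] for random coefficients. Their delays are deterministic, but their moment bound asks for no regularity in the space variable. It therefore still applies here and yields weak solutions. The same viewpoint reduces the question of strong solutions to one about an SDE whose coefficients inherit, in the space variable, the roughness in time of the past trajectory.

For scalar equations this roughness is just admissible. Pathwise uniqueness also holds in every dimension when the diffusion coefficient contains no delay. After the reduction, both statements (Theorem 2.1) follow from classical results [16, 22].

Our main result is Theorem 5.1. In every dimension, it determines all smooth delays for which Brownian motion with a delayed scalar volatility has a strong solution. They are the *ridge functions*, that is, the functions $\tau(x)=\tau_0(vx)$ with a fixed unit vector $v$. For every other delay there is no strong solution, pathwise uniqueness fails, and no subsequence of the Euler approximations converges in probability.

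The closest earlier counterexamples known to us are of a different kind. Tsirelson's path-dependent drift [21] is discontinuous. Barlow's non-degenerate scalar coefficients [2] have Hölder exponent below $1/2$. The multidimensional coefficients of Watanabe and Yamada [24] vanish at the starting point. In Theorem 5.1 the coefficients are smooth and uniformly elliptic, and the equation produces the irregularity itself. We borrow from [24] the use of the fact that Brownian motion does not hit points in dimension two or more. Detecting non-uniqueness through the separation of two nearby solutions is familiar from the work of Le Jan and Raimond [17] on flows driven by infinite-dimensional noise. The last step of our proof is an induction in the spirit of Norris' lemma, whose connection with the roughness of paths is developed in [10].

The method also applies to Markov equations. Under concavity assumptions, Watanabe and Yamada [24] proved pathwise uniqueness when the diffusion coefficient has a modulus of continuity $\rho$ with $\int_{0+}r\rho(r)^{-2}dr=\infty$. For scalar coefficients in the plane they needed only $\int_{0+}r\log(1/r)\rho(r)^{-2}dr=\infty$. Theorem 6.1 shows that uniform ellipticity permits no weakening of the first condition when $d\ge3$, or of the second when $d=2$. In particular, no Hölder exponent below one suffices. We are not aware of an earlier proof of this sharp statement, but we claim no priority for the Hölder case.

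We end the introduction with some notation. The inner product of $x,y\in\mathbb R^d$ is written $xy$, and $I_A$ is the indicator of $A$. The space $C_b^\infty$ consists of the smooth functions which are bounded together with all their derivatives. The letters $K$ and $c$ denote positive constants which may change from line to line. Throughout, $\gamma:=0.49$.

## 2 Equations with State-Dependent Delay

Fix $T>0$ and $0<h\le H$, and let $w$ be a $d$-dimensional Wiener process. We consider

$$
dx_t=\beta(x_t,y_t)\,dt+\alpha(x_t,y_t)\,dw_t,\qquad y_t=\big(x_{t-\tau_1(x_t)},\dots,x_{t-\tau_N(x_t)}\big),\tag{2.1}
$$

for $t\in[0,T]$, with $x=\xi$ on $[-H,0]$. Here $\beta$ takes values in $\mathbb R^d$ and $\alpha$ in $\mathbb R^{d\times d}$. A *solution* is a continuous adapted process satisfying (2.1) on some filtered probability space on which $w$ is a Wiener process. It is *strong* if it is adapted to the completed filtration of $w$. We make the following assumptions.

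**A-1.** The functions $\alpha$, $\beta$ and $\tau_j:\mathbb R^d\to[h,H]$ are locally Lipschitz continuous. The initial segment $\xi$ is deterministic and $1/2$-Hölder continuous.

**A-2.** There are constants $L>0$ and $\chi\ge2$ such that $x\beta(x,y)\vee|\alpha(x,y)|^2\le L(1+|x|^2+|y|^\chi)$ for all $x,y$.

**A-3.** The matrix $\alpha(x,y)$ is invertible for all $x,y$.

### 2.1 Reduction to Random Coefficients

For $t\in[t_0,t_0+h]$ and $u\in\mathbb R^d$, put $Y_t(u)=(x_{t-\tau_j(u)})_{j\le N}$. This field is determined by the path of $x$ up to time $t_0$. On $[t_0,t_0+h]$, equation (2.1) reads

$$
dx_t=b_t(x_t)\,dt+\sigma_t(x_t)\,dw_t,\qquad b_t(u)=\beta(u,Y_t(u)),\quad \sigma_t(u)=\alpha(u,Y_t(u)).\tag{2.2}
$$

Pass to the canonical space and take regular conditional probabilities given the past up to $t_0$, see [20, Theorem 1.2.10]. For almost every past, the process then solves (2.2) with deterministic continuous coefficients. The same applies jointly to two solutions which are driven by the same $w$ and agree up to $t_0$.

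### 2.2 Uniqueness

We use three classical facts.

* **(F1)** An SDE with continuous coefficients and an everywhere invertible diffusion matrix has uniqueness in law [20, Theorem 7.2.1 and Section 10.1].
* **(F2)** An SDE with a bounded measurable drift and a bounded, Lipschitz, uniformly elliptic diffusion coefficient has pathwise uniqueness [22].
* **(F3)** Let $e$ be a real continuous semimartingale and let $\varrho$ be a positive function with $\int_{0+}dr/\varrho(r)=\infty$. If $\int I_{\{0<e_t\le1\}}\varrho(e_t)^{-1}d\langle e\rangle_t<\infty$ almost surely, then the local time of $e$ at zero vanishes; see [16] and [18, Lemma IX.3.3].

**Theorem 2.1.** *Let A-1 and A-3 hold. Then uniqueness in law holds for (2.1). Pathwise uniqueness holds if $\alpha$ does not depend on $y$, and also if $d=1$.*

*Proof.* Each claim is proved by induction over intervals of length $h$.

By (F1), the conditional law of $x$ on $[t_0,t_0+h]$, given its past, is determined by that past. This gives uniqueness in law.

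Now let $x,x'$ be solutions with the same $w$ which agree up to $t_0$. They solve the same equation (2.2). If $\alpha$ does not depend on $y$, compose $b_t$ and $\sigma_t$ with the projection onto a large ball and apply (F2). The solutions agree until they leave the ball, and hence up to $t_0+h$.

Let $d=1$. On $[0,t_0]$, each path of $x$ is the sum of a Lipschitz function and a Brownian path run with a Lipschitz clock. Put $\varrho(r)=r\log(3/r)$. By Lévy's modulus of continuity and A-1, there is a finite random variable $C$ such that

$$
|\sigma_t(x'_t)-\sigma_t(x_t)|^2\le C\varrho(|x'_t-x_t|)\quad\text{whenever }|x'_t-x_t|\le1.\tag{2.3}
$$

By (F3), the local time of $x'-x$ at zero vanishes. Tanaka's formula gives

$$
d(x_t\vee x_t')=I_{\{x'_t>x_t\}}dx_t'+I_{\{x'_t\le x_t\}}dx_t .
$$

Hence $x\vee x'$ solves (2.2), and so it solves (2.1) up to $t_0+h$. It therefore has the same law as $x$ and as $x'$, which forces $x=x\vee x'=x'$. ∎

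## 3 Tamed Euler Scheme

Put $\kappa(n,t)=ih+\lfloor n(t-ih)\rfloor/n$ for $t\in[ih,(i+1)h)$, $i\geq 0$, and $\kappa(n,t)=t$ for $t<0$. Let $\beta^n=\beta/(1+n^{-1/2}|\beta|)$. The scheme is defined by $x^n=\xi$ on $[-H,0]$ and

$$
dx^n_t=b^n_t(x^n_{\kappa(n,t)})\,dt+\sigma^n_t(x^n_{\kappa(n,t)})\,dw_t,\tag{3.1}
$$

where

$$
b^n_t(u)=\beta^n(u,Y^n_t(u)),\qquad \sigma^n_t(u)=\alpha(u,Y_t^n(u)),\qquad Y^n_t(u)=\big(x^n_{\kappa(n,\,\kappa(n,t)-\tau_j(u))}\big)_{j\le N}.
$$

It is explicit and uses only $\xi$ and previously computed grid values.

### 3.1 Moment Bounds

The following is the case without jumps of [6, Lemma 3.2]. Let $p\ge2$. Consider a scheme of the form (3.1) on $[t_0,t_1]$, with step $1/n$ and arbitrary predictable random coefficients such that

$$
ub^n_t(u)\vee|\sigma_t^n(u)|^2\le L(M_n+|u|^2),\qquad |b_t^n(u)|\le n^{1/2}.\tag{3.2}
$$

If $EM_n^{p/2}$ and $E|x^n_{t_0}|^p$ are bounded in $n$, then so is $E\sup_{t_0\le t\le t_1}|x_t^n|^p$.

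**Lemma 3.1.** *Let A-1 and A-2 hold. Then $\sup_nE\sup_{t\le T}|x_t^n|^p<\infty$ for every $p\ge2$.*

*Proof.* On $[ih,(i+1)h]$, condition (3.2) holds with $M_n=1+K\sup_{-H\le t\le ih}|x^n_t|^\chi$. Bounds for all moments up to time $ih$ thus give bounds for all moments up to time $(i+1)h$. ∎

### 3.2 Convergence in $\mathcal L^q$

**Theorem 3.1.** *Let A-1 to A-3 hold. Then (2.1) has a solution $x$, and $x^n$ converges to it in law in $C([0,T];\mathbb R^d)$. If a subsequence of $(x^n)$ converges in probability, its limit is a strong solution. If pathwise uniqueness holds, in particular in the two cases of Theorem 2.1, then the solution is strong and*

$$
\lim_{n\to\infty}E\sup_{t\le T}|x_t-x_t^n|^q=0\qquad\text{for every }q>0.\tag{3.3}
$$

*Proof.* Until $|x^n|$ reaches a given level, the coefficients in (3.1) are bounded uniformly in $n$. Together with Lemma 3.1, this shows that $(x^n)$ is tight.

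Suppose that continuous paths $\varphi^n$ converge uniformly to $\varphi$. The coefficients of (3.1) evaluated along $\varphi^n$ then converge, uniformly in time, to those of (2.1) evaluated along $\varphi$. Indeed, $\varphi$ is uniformly continuous and $|\beta^n-\beta|\le n^{-1/2}|\beta|^2$. By the convergence theorem for stochastic integrals [15, Theorem 2.2], every limit in law of $(x^{n_i},x^{m_i},w)$, with $n_i,m_i\to\infty$, consists of two solutions and the Wiener process driving both.

With Theorem 2.1, this proves the first claim. It also proves the second, since $x^n$ is adapted to $w$. Under pathwise uniqueness the two limiting solutions coincide, so $x^n$ converges in probability by the criterion of Gyöngy and Krylov [8, Lemma 1.1]. Lemma 3.1 then gives (3.3). ∎

## 4 SDE with a Rough Scalar Coefficient

In this section $\sigma:[0,2]\times\mathbb R^d\to(0,\infty)$ is deterministic, Hölder continuous, bounded and bounded away from zero. We consider the $d$-dimensional equation

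$$
dx_t=\sigma_t(x_t)\,dw_t.\tag{4.1}
$$

### 4.1 Pairs of Solutions

A *pair* consists of two solutions $x,x'$ on $[0,2]$ with deterministic initial points, the same filtration and the same $w$. The doubled system has bounded continuous coefficients, so pairs exist for all initial points [20, Theorem 6.1.7]. All constants below are independent of the pair.

Fix a subspace $V\subset\mathbb R^d$ of dimension $m\ge2$, with orthogonal projection $\Pi$. Put

$$
e_t=\Pi(x'_t-x_t),\qquad D_t=\sigma_t(x_t')-\sigma_t(x_t),
$$

so that $de_t=D_t\,\Pi dw_t$. Let $G_2(r)=r^2\log(1/r)$, and $G_m(r)=r^2$ for $m\ge3$.

**Lemma 4.1.** *If $e_0\ne0$, then almost surely $e$ never vanishes. For every pair and every $r\in(0,1/2]$,*

$$
E\int_0^2D_t^2\,I_{\{|e_t|\le4r\}}\,dt\le KG_m(r).\tag{4.2}
$$

*Proof.* The coordinates of $e$ in an orthonormal basis of $V$ are orthogonal martingales with the common bracket $C_t=\int_0^tD_s^2ds\le K$. By Knight's theorem, $e_t=e_0+B_{C_t}$ for an $m$-dimensional Brownian motion $B$. Since $m\geq 2$, this process does not hit the origin when $e_0\neq0$. The left side of (4.2) is at most

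$$
\int_0^KP(|e_0+B_s|\le4r)\,ds\le K\int_0^K\min(1,r^ms^{-m/2})\,ds\le KG_m(r).\qquad∎
$$

Fix $x_*\in\mathbb R^d$, and define for $0<\delta\le1$

$$
\zeta_\delta=\inf\{t\ge0:\ t\vee|x_t-x_*|\vee|x_t'-x_*|\ge\delta\}.
$$

**Lemma 4.2.** *Suppose that there are $\delta$, $j_0$ and a summable sequence $(\epsilon_j)$ such that, for every pair and every $j\ge j_0$,*

$$
E\int_0^{\zeta_\delta}I_{\{2^{-j}\le|e_t|\le2^{1-j}\}}\,dt\le\epsilon_j.\tag{4.3}
$$

*Then, on every interval $[0,t_1]$ with $t_1>0$, equation (4.1) started at $x_*$ has no strong solution and pathwise uniqueness fails.*

*Proof.* Take $v\in V\setminus\{0\}$ and pairs started at $(x_*,x_*+v/n)$. For these pairs $e$ never vanishes, so

$$
\int_0^1P\big(t<\zeta_\delta,\ |e_t|<2^{1-j}\big)\,dt\le\sum_{i\ge j}\epsilon_i\qquad(j\geq j_0).\tag{4.4}
$$

The laws of $(x,x',w)$ are tight, and any limit point is a pair started at $(x_*,x_*)$. The event in (4.4) is open in path space. By the portmanteau theorem and Fatou's lemma, (4.4) holds for the limiting pair. Letting $j\to\infty$, we find that almost surely $x_t\ne x_t'$ for almost every $t<\zeta_\delta$. Since $\zeta_\delta>0$, pathwise uniqueness fails on every $[0,t_1]$.

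By (F1) and the identity $w=\int\sigma_t(x_t)^{-1}dx_t$, the joint law of $(x,w)$ is the same for all solutions started at $x_*$. If one solution had the form $x=F(w)$, then all would, with the same $F$. This would imply pathwise uniqueness. (This last argument is standard; see [4].) ∎

### 4.2 Two Auxiliary Lemmas

Call a real function $f$ *rough at* $s_0$ if there are $c,z_0>0$ and an open interval $J\ni s_0$ such that

$$
\int_{s}^{s+\ell}|f(u+z)-f(u)-A|^2\,du\ge c\,|z|\,\ell\tag{4.5}
$$

whenever $A\in\mathbb R$, $|z|\le z_0$, $\ell\ge|z|^{5/6}$ and $[s,s+\ell]\subset J$.

**Lemma 4.3.** *Let $f$ be a real Itô process on $[0,T]$ with bounded drift and with $d\langle f\rangle_t=q_t\,dt$, where $q$ is bounded and continuous. Almost surely, $f$ is rough at every $s_0\in(0,T)$ with $q_{s_0}>0$.*

*Proof.* Fix $T'<T$. For $s\le T'$ and small $z>0$, set

$$
R(s,z)=\int_s^{s+z^{5/6}}\Big\{(f_{u+z}-f_u)^2-\int_u^{u+z}q_t\,dt\Big\}\,du.
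$$

Let $p\ge2$. Replacing $f$ by its martingale part changes the integrand by $O(z^{3/2})$ in $\mathcal L^p$. After this replacement, the values of the integrand at $u,u+z,u+2z,\dots$ are martingale differences with $\mathcal L^p$ norms at most $Kz$. Apply Burkholder's inequality to their sum, which has $O(z^{-1/6})$ terms, and integrate over $u\in[s,s+z]$. This gives $\|R(s,z)\|_{\mathcal L^p}\le Kz^{23/12}$.

Take $p=72$. By the Borel–Cantelli lemma, almost surely $|R(i/n,1/n)|\le n^{-15/8}$ for all large $n$ and all $i\le nT'$. The paths of $f$ are $\gamma$-Hölder continuous. So, for $z\in[1/(n+1),1/n]$ and $|s-i/n|\le1/n$,

$$
|R(s,z)-R(i/n,1/n)|=O(z^{1+2\gamma})+O(z^{5/6+3\gamma}).
$$

Consequently $\sup_{s\le T'}|R(s,z)|=o(z^{11/6})$ almost surely.

Let $\ell=z^{5/6}$. For $s$ near $s_0$ and small $z$, the mean square of $f_{u+z}-f_u$ over $u\in[s,s+\ell]$ is therefore at least $q_{s_0}z/2$. Its mean is

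$$
\frac1\ell\int_0^z(f_{s+\ell+u}-f_{s+u})\,du=O(z\ell^{\gamma-1})=o(z^{1/2}).
$$

Its variance is thus at least $q_{s_0}z/4$, which is (4.5) for this $\ell$. At least half of any longer interval is covered by disjoint intervals of length $z^{5/6}$. The case $z<0$ follows by translation. ∎

By a *derivative of* $\tau$ we mean a partial derivative of any order, including $\tau$ itself.

**Lemma 4.4.** *Suppose that $\tau\in C^\infty(\mathbb R^d)$ is not a ridge function. Then there are an open ball $\mathcal O$, a subspace $V$ of dimension $m\ge2$ and derivatives $g_1,\dots,g_m$ of $\tau$ such that, at every point of $\mathcal O$:*

1. *$\nabla\tau\ne0$;*
2. *$\nabla g\in V$ for every derivative $g$ of $\tau$;*
3. *$\nabla g_1,\dots,\nabla g_m$ is a basis of $V$.*

*Proof.* Let $V(x)$ be the span of the gradients at $x$ of all derivatives of $\tau$. Let $m$ be the maximum of $\dim V(x)$ over the non-empty open set $U=\{\nabla\tau\ne0\}$.

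On a small ball around a maximiser, $V(x)$ has a smooth basis $\nabla g_1(x),\dots,\nabla g_m(x)$. The partial derivatives of these vectors again lie in $V(x)$. Every partial derivative of $\nabla g_1\wedge\dots\wedge\nabla g_m$ is then a multiple of this product, so $V(x)$ is constant on the ball.

It remains to exclude $m=1$. In that case every point of $U$ is a maximiser. Hence, near any $x\in U$, the value $\tau(y)$ depends only on $vy$, where $v=\nabla\tau(x)$. The set $\{y\in x+v^\perp:\nabla\tau(y)=v\}$ is then both open and closed in the hyperplane $x+v^\perp$, so it is the whole hyperplane. Two such hyperplanes with non-parallel normals would intersect, which is impossible. All gradients of $\tau$ are therefore parallel, and $\tau$ is a ridge function. ∎

### 4.3 Non-Existence of Strong Solutions

**Theorem 4.1.** *Suppose that $\tau\in C_b^\infty$ is not a ridge function, and let $x_*$ belong to the ball $\mathcal O$ of Lemma 4.4. Let $f:\mathbb R\to(0,\infty)$ be $\gamma$-Hölder continuous, bounded, bounded away from zero, and rough at $-\tau(x_*)$. Then*

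$$
dx_t=f(t-\tau(x_t))\,dw_t,\qquad x_0=x_*,
$$

*has no strong solution on any interval $[0,t_1]$ with $t_1>0$.*

*Proof.* We verify (4.3) for $\sigma_t(x)=f(t-\tau(x))$ and the subspace $V$ of Lemma 4.4. Choose $\delta\le1/2$ so small that the closed ball of radius $2\delta$ about $x_*$ lies in $\mathcal O$ and, for $x,x'$ in this ball,

$$
|\Pi(x'-x)|\le K\max_{i\le m}|g_i(x')-g_i(x)|.\tag{4.6}
$$

This is possible by properties 2 and 3. We also require that $t-\tau(x)$ stays in a compact subset of the interval $J$ from (4.5) when $t\vee|x-x_*|\le\delta$.

For a derivative $g$ of $\tau$, put $z^g_t=g(x_t')-g(x_t)$. By Itô's formula, $dz^g_t=\mu^g_t\,dt+v^g_t\,dw_t$, where

$$
v^g_t=\sigma_t(x'_t)\big(\nabla g(x'_t)-\nabla g(x_t)\big)+D_t\nabla g(x_t)\tag{4.7}
$$

and $2\mu_t^g=\sigma_t(x'_t)^2\Delta g(x_t')-\sigma_t(x_t)^2\Delta g(x_t)$. Property 2 gives, for $t<\zeta_{2\delta}$,

$$
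|z^g_t|\le K|e_t|,\qquad|\mu^g_t|+|v^g_t|\le K(|e_t|+|D_t|).\tag{4.8}
$$

Constants may depend on $g$. We drop the superscript when $g=\tau$, and note that $|D_t|\le K|z_t|^\gamma$. Throughout, $r>0$ is small.

*Step 1. An occupation estimate.* We claim that, for every $\lambda>0$,

$$
E\int_0^{\zeta_{2\delta}}I_{\{|e_t|\le3r,\ |z^g_t|\le\lambda\}}|v^g_t|^2\,dt\le K\lambda r\log(1/r).\tag{4.9}
$$

Choose $\phi\in C^2(\mathbb R)$ with $\phi(0)=\phi'(0)=0$ and $I_{[-\lambda,\lambda]}\le\phi''\le I_{[-2\lambda,2\lambda]}$. Then $|\phi'|\le2\lambda$ and $0\le\phi(z)\le2\lambda|z|$. Fix a smooth function $\psi$ on $V$ with $I_{\{|e|\le3\}}\le\psi\le I_{\{|e|\le4\}}$.

Up to $\zeta_{2\delta}$, the process $\phi(z^g_t)\psi(e_t/r)$ lies between $0$ and $K\lambda r$. Its drift is

$$
\tfrac12\phi''\psi\,|v^g|^2+\phi'\psi\,\mu^g+r^{-1}\phi'D\,v^g\nabla\psi+\tfrac12r^{-2}\phi D^2\Delta\psi .
$$

By (4.8), the last three terms are bounded in absolute value by $K\lambda(r+D_t^2/r)I_{\{|e_t|\le4r\}}$. Taking expectations and using (4.2) proves (4.9).

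*Step 2. The two delays are rarely far apart.* For a time-dependent event $A$, write

$$
\mathcal N_r(A)=E\int_0^{\zeta_\delta}I_{\{|e_t|\le2r\}}I_{A_t}\,dt .
$$

We claim that

$$
\mathcal N_r\big(|z|>r^{5/2}\big)\le Kr\log^2(1/r).\tag{4.10}
$$

Let $r^{5/2}\le\lambda\le Kr$. Put $\ell=\lambda^{3/4}$, fix $t$, and let $s=t+\ell^2$. We work conditionally on $\mathscr F_t$, on the event

$$
A_t=\{t<\zeta_\delta,\ |e_t|\le2r,\ \lambda\le|z_t|\le2\lambda\},
$$

and write $\|\cdot\|_p$ for conditional $\mathcal L^p$ norms. Let $\pi$ be the minimum of $\zeta_{2\delta}$ and the first time after $t$ at which $|e|=3r$ or $|z|=3\lambda$.

Since $r\le\lambda^{2/5}$, all coefficients in the equations for $e$ and $z$ are bounded by $K\lambda^{2/5}$ on $[t,\pi]$. For every $p\ge2$, the Burkholder–Davis–Gundy inequality gives

$$
\|e_{s\wedge\pi}-e_t\|_p+\|z_{s\wedge\pi}-z_t\|_p\le K\lambda^{23/20},\qquad
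\Big\|\sup_{t\le u\le s}\big(|x_u-x_t|+|x_u'-x'_t|\big)\Big\|_p\le K\ell.\tag{4.11}
$$

On $\{\pi\le s\}$, either $e$ has moved by $r\ge c\lambda$, or $z$ has moved by $\lambda$, or one of $x,x'$ has moved by $\delta$. Markov's inequality with $p=14$ yields

$$
P(\pi\le s\mid\mathscr F_t)\le K\lambda^2.\tag{4.12}
$$

We now approximate the delayed time $s-\tau(x_s)$ by one Euler step,

$$
U=t-\tau(x_t)-\sigma_t(x_t)\nabla\tau(x_t)(w_s-w_t).
$$

Taylor's formula and the Hölder continuity of $\sigma$ give $\|s-\tau(x_s)-U\|_2\le K\ell^{1+\gamma}$. Define

$$
\bar v=\sigma_t(x_t')\big(\nabla\tau(x'_t)-\nabla\tau(x_t)\big)+\big(f(U-z_t)-f(U)\big)\nabla\tau(x_t).
$$

Compare this with (4.7) at time $s$, where $D_s=f(s-\tau(x_s)-z_s)-f(s-\tau(x_s))$. By (4.11),

$$
\|(v_s-\bar v)I_{\{s<\pi\}}\|_2\le K\big(r\ell^\gamma+\ell+\ell^{\gamma(1+\gamma)}+\lambda^{23\gamma/20}\big)\le K\lambda^{0.54}.\tag{4.13}
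$$

The four terms come from freezing $\sigma(x')$, the gradients of $\tau$, the delayed time and $z$, respectively.

Conditionally, $U$ is Gaussian with mean $u_0=t-\tau(x_t)$ and standard deviation between $c\ell$ and $K\ell$. Its density is therefore at least $c/\ell$ on $[u_0,u_0+\ell]$. For small $r$ this interval lies in $J$, and $\ell\ge|z_t|^{5/6}$. The first term of $\bar v$ is $\mathscr F_t$-measurable. Projecting $\bar v$ onto the direction of $\nabla\tau(x_t)$ and applying (4.5), we get $\|\bar v\|_2\ge c\lambda^{1/2}$.

Since $\bar v$ is bounded, (4.12) and (4.13) now imply

$$
E\big(|v_s|^2I_{\{s<\pi\}}\mid\mathscr F_t\big)\ge c\lambda\quad\text{on }A_t.
$$

On $A_t\cap\{s<\pi\}$ we have $s<\zeta_{2\delta}$, $|e_s|\le3r$ and $|z_s|\le3\lambda$. Take expectations, integrate over $t$, and apply (4.9) with $3\lambda$ in place of $\lambda$. The result is

$$
\mathcal N_r(\lambda\le|z|\le2\lambda)\le Kr\log(1/r).
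$$

By (4.8), only $O(\log(1/r))$ of the values $\lambda=2^ir^{5/2}$, $i\ge0$, contribute. Summing over them proves (4.10).

*Step 3. Induction over the derivatives.* We claim that for every derivative $g$ of $\tau$ there is $\epsilon\in(0,1/2]$ such that

$$
\mathcal N_r\big(|z^g|>r^{1+\epsilon}\big)\le Kr^\epsilon.\tag{4.14}
$$

For $g=\tau$, this follows from (4.10). Suppose that it holds for $g$. By (4.9) and Chebyshev's inequality,

$$
\mathcal N_r\big(|z^g|\le r^{1+\epsilon},\ |v^g|>r^{1+\epsilon/4}\big)\le Kr^{\epsilon/2}\log(1/r).
$$

Combine this with (4.10) and (4.14). Outside a set of $\mathcal N_r$-measure at most $Kr^{\epsilon/5}$, we have both $|v^g|\le r^{1+\epsilon/4}$ and $|D|\le Kr^{5\gamma/2}\le Kr^{6/5}$. Where these bounds hold, (4.7) gives

$$
|z^{\partial_ig}|\le K(|v^g|+|D|)\le r^{1+\epsilon/5}.
$$

Thus (4.14) holds for $\partial_ig$ with $\epsilon/5$ in place of $\epsilon$.

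Finally, by (4.6), the inequality $|e_t|\ge r$ forces $|z_t^{g_i}|\ge cr$ for some $i\le m$. Hence (4.14) gives $\mathcal N_r(|e|\ge r)\le Kr^\epsilon$ for some $\epsilon>0$. This is (4.3) with $\epsilon_j=K2^{-\epsilon j}$, and Lemma 4.2 completes the proof. ∎

## 5 Application to Delay Equations

Consider the following special case of (2.1), in which $a$ is real-valued:

$$
dx_t=a\big(x_{t-\tau(x_t)}\big)\,dw_t,\quad t\in[0,T],\qquad x=\xi\ \text{ on }[-H,0].\tag{5.1}
$$

**B-1.** The functions $a$ and $\tau$ belong to $C_b^\infty(\mathbb R^d)$, with $\inf a>0$ and $h\le\tau\le H$. The function $a$ is not constant, and $\xi$ is as in A-1.

**Theorem 5.1.** *Let $d\ge1$ and $T>H$, and let B-1 hold. The following statements are equivalent.*

1. *The delay $\tau$ is a ridge function.*
2. *Pathwise uniqueness holds for (5.1).*
3. *The scheme (3.1) converges to a solution in the sense of (3.3).*
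4. *A subsequence of the scheme converges in probability in $C([0,T];\mathbb R^d)$.*
5. *Equation (5.1) has a strong solution.*

*Proof.* Assumptions A-1 to A-3 hold, so $2\Rightarrow3\Rightarrow4\Rightarrow5$ follows from Theorem 3.1.

*Proof of $1\Rightarrow2$.* Let $\tau(x)=\tau_0(vx)$. Take two solutions with the same $w$ which agree up to $t_0$. On $[t_0,t_0+h]$ the random coefficient $\sigma_t(u)$ depends only on $vu$. So (2.3) holds with $|v(x_t'-x_t)|$ in place of $|x_t'-x_t|$. By (F3) and Tanaka's formula, $|v(x'-x)|$ is a martingale started at zero, and hence it vanishes. The two solutions then have the same integrand, so they agree up to $t_0+h$.

*Proof of $5\Rightarrow1$.* Suppose that $x$ is a strong solution and that $\tau$ is not a ridge function. Let $\mathcal O$ be the ball of Lemma 4.4, and fix $t_0\in(H,T)$. We first show that the event

$$
\Omega_0=\big\{x_{t_0}\in\mathcal O,\ \ \nabla a(x_t)\ne0\text{ for all }t\in[t_0-H,t_0-h]\big\}
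$$

has positive probability. Since $a$ is not constant, there is a smooth path $\varphi$ starting at $\xi_0$ with these two properties. Every path uniformly close to $\varphi$ has them too. By Girsanov's theorem, there is an equivalent measure under which $x-\varphi$ is the integral of a bounded scalar process against a Wiener process. It is then a Brownian motion run with a clock bounded by $Kt$, so it stays in any given ball about the origin up to $t_0$ with positive probability. Hence $P(\Omega_0)>0$.

The Itô process $a(x_t)$ satisfies the hypotheses of Lemma 4.3, with

$$
q_t=|\nabla a(x_t)|^2\,a(x_{t-\tau(x_t)})^2.
$$

Define

$$
f(u)=a\big(x_{(t_0+u)^+\wedge t_0}\big),\qquad x_*=x_{t_0}.
$$

Almost surely on $\Omega_0$, the function $f$ is rough at $-\tau(x_*)$, and all hypotheses of Theorem 4.1 hold.

The event $\Omega_0$ and the data $f,x_*$ are determined by $w|_{[0,t_0]}$, which is independent of $\tilde w_t=w_{t_0+t}-w_{t_0}$. For $t\le h\wedge(T-t_0)$, the process $\tilde x_t=x_{t_0+t}$ satisfies

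$$
d\tilde x_t=f(t-\tau(\tilde x_t))\,d\tilde w_t,\qquad\tilde x_0=x_*.\tag{5.2}
$$

Since $x$ is strong, $\tilde x_t$ is a measurable function of $w|_{[0,t_0]}$ and $\tilde w|_{[0,t]}$. The integral in (5.2) is an almost sure limit of Riemann sums along a subsequence. By Fubini's theorem, for almost every fixed value of $w|_{[0,t_0]}$, the process $\tilde x$ is a strong solution of (5.2) with deterministic $f$ and $x_*$. On $\Omega_0$ this contradicts Theorem 4.1. ∎

**Example.** Let $d\ge2$, $T>3$, $\xi=0$ and $a(y)=2+\sin y^1$. For $\tau(x)=2+\sin x^1$, equation (5.1) has a unique strong solution. For $\tau(x)=2+\exp(-|x|^2)$, it has a weak solution which is unique in law, but no strong solution.

**Remark 5.1.** The obstruction is not particular to the Euler scheme. If measurable functionals of $w$ converged in probability to a solution $x$, then $x$ would be a function of $w$. It would then be strong, because the increments of $w$ after time $t$ are independent of $\mathscr F_t$. So, when $\tau$ is not a ridge function, no numerical method based on the driving noise converges strongly.

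**Remark 5.2.** The results above do not cover vanishing delays or degenerate noise. The characterisation in Theorem 5.1 is for the class (5.1), and we do not classify general matrix-valued coefficients.

## 6 Application to Markov Equations

**Theorem 6.1.** *Let $d\ge2$. Let $\rho:[0,\infty)\to[0,\infty)$ be concave and non-decreasing, with $\rho(0)=0$ and*

$$
\int_0^{1/2}\frac{r\log(1/r)}{\rho(r)^2}\,dr<\infty\quad\text{if }d=2,\qquad\int_0^{1/2}\frac{r}{\rho(r)^2}\,dr<\infty\quad\text{if }d\ge3.\tag{6.1}
$$

*Then there is a function $\sigma:\mathbb R^d\to[1/2,3/2]$ with $|\sigma(x)-\sigma(y)|\le\rho(|x-y|)$ such that, for every initial point and every time interval, the equation $dx_t=\sigma(x_t)\,dw_t$ has no strong solution and pathwise uniqueness fails.*

*Proof.* Let $\nu=2$ if $d=2$, and $\nu=1$ otherwise. The numbers $L_j=2^j\rho(2^{-j})$ are non-decreasing, and (6.1) gives $\sum_j(j+1)^{\nu-1}L_j^{-2}<\infty$. For $k\ge1$, put

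$$
m_k=\min\{j\ge0:L_j\ge4^k\},\qquad n_k=m_k+4k.
$$

Then $n_{k+1}\ge n_k+4$. Moreover,

$$
\sum_k16^{-k}m_k^\nu\le K\sum_j(j+1)^{\nu-1}\sum_{k:\,4^k>L_j}16^{-k}\le K\sum_j(j+1)^{\nu-1}L_j^{-2},
$$

and therefore

$$
\sum_k16^{-k}n_{k+1}^\nu<\infty.\tag{6.2}
$$

For a small constant $\eta>0$, define

$$
\sigma(x)=1+\eta\sum_{l=1}^d\sum_{i\ge1}4^i2^{-n_i}\sin(2^{n_i}x^l).
$$

This function has the bounded modulus of continuity $\omega(u)=2d\eta\sum_i4^i\min(u,2^{-n_i})$.

Let $r=2^{-j}$ with $n_k\le j<n_{k+1}$. For $i>k$ we have $2^{-n_i}\le16^{k+1-i}r$. Summing geometric series gives

$$
\omega(u)\le K\eta\,4^k\sqrt{ru}\qquad(0\le u\le6r).\tag{6.3}
$$

In particular, $\sigma$ is $1/2$-Hölder continuous, and $\omega(r)\le K\eta\rho(r)$ because $4^k\le L_j$. We fix $\eta$ so small that $\omega\le\rho$ and $|\sigma-1|\le1/2$.

Let $\ell=2\pi2^{-n_k}$ and $r\le|e|\le2r$. Choose $l$ with $|e^l|\ge r/\sqrt d$. Regard $\sigma(y+e)-\sigma(y)$ as a function of $y^l$ on an interval of length $\ell$, and consider its normalised Fourier coefficient at frequency $2^{n_k}$.

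* The terms with $i>k$, and those in the other coordinates, contribute zero.
* The term $i=k$ contributes a number of modulus $\eta4^k2^{-n_k}|\sin(2^{n_k}e^l/2)|\ge\frac25\eta4^k|e^l|$.
* The terms with $i<k$ contribute at most $\frac13\eta4^k|e^l|$ in total.

By the Cauchy–Schwarz inequality, it follows that for every $x$,

$$
\ell^{-d}\int_{x+[0,\ell]^d}|\sigma(y+e)-\sigma(y)|^2\,dy\ge c\,16^kr^2.\tag{6.4}
$$

Take any pair, with $V=\mathbb R^d$. Since $\sigma$ is Hölder continuous and uniformly elliptic, $x$ is a Markov process in the given filtration. By the parametrix construction [7, Chapter 1], its transition density $p_t(x,y)$ differs from the Gaussian density with frozen coefficient by $o(t^{-d/2})$ as $t\to0$, uniformly in $x,y$. Hence $p_{\ell^2}(x,y)\ge c\ell^{-d}$ for $y\in x+[0,\ell]^d$ when $k$ is large.

Fix $t\le1$, and put $s=t+\ell^2$ and $\bar D=\sigma(x_s+e_t)-\sigma(x_s)$. On the event $A_t=\{r\le|e_t|\le2r\}$, inequality (6.4) gives

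$$
E(\bar D^2\mid\mathscr F_t)\ge c\,16^kr^2.
$$

Let $\vartheta$ be the first time after $t$ at which $|e|=4r$. On $A_t$,

$$
|\bar D|\le|D_s|I_{\{s<\vartheta\}}+\omega(|e_{s\wedge\vartheta}-e_t|).
$$

For $\vartheta\le s$ this holds because $|\bar D|\le\omega(2r)$ and $|e_\vartheta-e_t|\ge2r$. On $[t,\vartheta]$ we have $|D|\le K4^kr$. So (6.3) and $\ell\le2\pi16^{-k}$ yield

$$
E\big(\omega(|e_{s\wedge\vartheta}-e_t|)^2\mid\mathscr F_t\big)\le K16^kr\cdot4^kr\ell\le K4^{-k}16^kr^2 .
$$

For large $k$ we conclude that

$$
E\big(D_s^2I_{\{|e_s|\le4r\}}\mid\mathscr F_t\big)\ge c\,16^kr^2\quad\text{on }A_t.
$$

Integrating over $t$ and using (4.2), we obtain

$$
\int_0^1P(A_t)\,dt\le K\frac{G_d(r)}{16^kr^2}\le Kj^{\nu-1}16^{-k}.
$$

The sum of these bounds over $n_k\le j<n_{k+1}$ is at most $K16^{-k}n_{k+1}^\nu$. By (6.2) they are summable over $j$, and Lemma 4.2 applies at every initial point. ∎

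**Remark 6.1.** Theorem 6.1 covers moduli which behave near zero like $r\log^\theta(1/r)$, for $\theta>1/2$ when $d\ge3$ and for $\theta>1$ when $d=2$. The resulting coefficients are Hölder continuous of every order below one. For general background on strong and weak solutions, see [3, 5].
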